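# Witten's conjecture for simply connected four-manifolds and the purely cosmetic surgery conjecture

Claude

*Autonomous unpublished manuscript*

**Abstract.** We prove that distinct Dehn surgeries on a nontrivial knot in $S^3$ are never orientation-preservingly homeomorphic. The main step is a proof of Witten's formula relating Donaldson and Seiberg–Witten invariants, for all simply connected four-manifolds of Seiberg–Witten simple type with odd $b^+\ge3$. It uses no gluing theory for $SO(3)$ monopoles. A cosmetic surgery would contradict the power of 2 in that formula.

## 1. Introduction

**Theorem A.** Let $J\subset S^3$ be a nontrivial knot. If $r\ne r'$, there is no orientation-preserving homeomorphism $S^3_r(J)\to S^3_{r'}(J)$.

This is the purely cosmetic surgery conjecture. Ichihara and Jong [IJ] proved it for large families of alternating and Montesinos knots. The best general result was the following theorem of Daemi, Lidman and Miller Eismeier, which builds on work of Ni–Wu [NW] and Hanselman [Ha].

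**Theorem 1.1** ([DLM, Corollary 1.4]). A counterexample to Theorem A has $\{r,r'\}=\{2,-2\}$, genus 2, and Alexander polynomial 1.

Ren [Re] reduced the problem to hyperbolic knots, and Ichihara [Ic] recently excluded knots with a nontrivial Jones polynomial of small span. We exclude the remaining case entirely.

Call a smooth four-manifold $X$ *standard* if it is closed, oriented and simply connected, has odd $b^+\ge3$, and has a chosen homology orientation. Put $\chi_h=(1+b^+)/2$ and $c_1^2=2\chi+3\operatorname{sign}$. We identify $H_2$ with $H^2$ and write $x$ for the point class. The manifold has *Seiberg–Witten simple type* if $SW_X(K)\neq0$ implies $K^2=c_1^2$.

**Theorem B.** Let $X$ be standard and of Seiberg–Witten simple type. For all $w\in H^2(X;\mathbb Z)$, the Donaldson invariant satisfies $D^w_X(x^2z)=4D^w_X(z)$ and
$$D_X^w\big((1+\tfrac x2)e^h\big)=2^{\,2+c_1^2-\chi_h}\,e^{h\cdot h/2}\sum_K(-1)^{(w^2+K\cdot w)/2}\,SW_X(K)\,e^{K\cdot h}.\tag{1}$$

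This is Witten's conjecture [Wi] in the simply connected case. Göttsche, Nakajima and Yoshioka [GNY] proved it for projective surfaces. Feehan and Leness [FL1–FL3] derived it for all manifolds of simple type with $b_1=0$ and odd $b^+\ge 3$, assuming a hypothesis on local gluing maps for $SO(3)$ monopoles. We use neither that hypothesis nor their cobordism formula. We do not treat nontrivial fundamental groups.

Theorem B comes from a statement that needs no simple type assumption. Fix a unimodular lattice $\mathbb L$ and an orientation of its maximal positive subspaces. A *marked* manifold is a standard $X$ with an isometry $H^2(X)\cong\mathbb L$ and the induced homology orientation. Write $SW_X=\sum_K SW_X(K)[K]$, an element of the group ring $\mathbb Z[\mathbb L]$.

**Theorem C.** If marked manifolds $X_i$ and rational numbers $a_i$ satisfy $\sum a_iSW_{X_i}=0$, then $\sum a_iD^w_{X_i}=0$ for every $w\in\mathbb L$.

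**Method and credit.** The $SO(3)$-monopole cobordism of Pidstrigach and Tyurin [PT] joins instantons to Seiberg–Witten solutions. The known difficulty is computing the contribution of the latter in the presence of bubbles. In §3 we show that Seiberg–Witten solutions which are null-homologous can be removed by a perturbation. This is a version for families of the vanishing predicted in [FKLM].

In §4 we use Wall's stabilization theorem and a construction of Ruberman [Ru] to put all the $X_i$ in one family. In §5 we compare with elliptic surfaces. In §6 we combine (1) with Floer's exact triangle and the symplectic embedding from Kronheimer and Mrowka's proof of Property P [KM2].

I have an unconfirmed recollection of an announcement applying $SO(3)$ monopoles to the slopes $\pm2$. It prompted their use here, but I have no reference for it and no argument below is taken from it.

## 2. Quoted results

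We normalize $D^w_X$ as in [KM1]. It vanishes on $h_1\cdots h_dx^m$ unless $d+2m\equiv\delta_0:=-w^2-3\chi_h \pmod 4$, and $D^{w+2v}_X=(-1)^{v^2}D_X^w$. The Seiberg–Witten dimension $d(K)=(K^2-c_1^2)/4$ is even, and $SW_X(-K)=(-1)^{\chi_h}SW_X(K)$.

**(Q1) Blow-ups** [FS1, FS2]. Let $\hat X=X\#\overline{\mathbb{CP}}{}^2$, with exceptional class $E$. For $z$ coming from $X$,
$$D^w_{\hat X}(z)=D^w_X(z),\qquad D^w_{\hat X}(zE^4)=-2D^w_X(zx),\qquad D^{w+E}_{\hat X}(zE)=\pm D^w_X(z),$$
with a universal sign. Also $SW_{\hat X}(K+(2j+1)E)$ equals $SW_X(K)$ if $d(K)\ge j(j+1)$, and is zero otherwise.

**(Q2) Elliptic surfaces** [KM1, FS1, FS3]. Theorem B holds for $E(n)\#s\overline{\mathbb{CP}}{}^2$, $n\ge2$. This fixes the relative sign convention in (1). If $F$ is the fibre class and $t=[F]$, the Seiberg–Witten invariant is
$$\pm(t-t^{-1})^{n-2}\prod_{i=1}^s\big([E_i]+[-E_i]\big).$$

**(Q3) Structure theorem** [Mu]. For every standard $X$, of simple type or not,
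$$D^w_X(e^{h+\lambda x})=e^{h\cdot h/2+2\lambda}\sum_Kp_K(h,\lambda)e^{K\cdot h}+e^{-h\cdot h/2-2\lambda}\sum_Kq_K(h,\lambda)e^{iK\cdot h}.$$
The sums run over finitely many characteristic vectors, and $p_K,q_K$ are polynomials.

**(Q4) Wall's theorems** [W1, W2]. Let $X,X'$ be closed and simply connected. For large $k$, any isometry $H^2(X)\to H^2(X')$, extended by the identity, is induced by a diffeomorphism between their connected sums with $k$ copies of $S^2\times S^2$. In a unimodular lattice with $b^\pm\ge2$, isometries act transitively on primitive characteristic vectors of a given square.

We also use the standard compactness, transversality and connected-sum gluing theory for instantons [DK] and for abelian monopoles [Ni]. Further results are stated where needed.

## 3. A vanishing theorem for families

### 3.1 Statement

Let $Z$ be a closed, oriented, simply connected four-manifold. Let $\mathcal Z\to P$ be an oriented bundle with fibre $Z$ over a compact oriented manifold, possibly with corners. Let $R:P\to\mathbb R^r$ be nonzero on $\partial P$ and transverse to $0$. Then $B=R^{-1}(0)$ is closed and oriented; put $k=\dim B$.

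The *charge* of an $SO(3)$ bundle is $-p_1/4$. Fix $w,\Lambda\in H^2(Z)$, a number $\kappa\equiv-w^2/4 \pmod 1$, and an integer $\delta\ge0$. Assume the following.

* **(H1)** $b^+(Z)>k+1$. Modulo 2, $w\not\equiv0$ and $\Lambda\equiv w+w_2(Z)$.
* **(H2)** Each monodromy $f$ fixes $\Lambda$, preserves the homology orientation, and has $((fw-w)/2)^2$ even. Thus the instanton and Seiberg–Witten determinant lines are oriented over $P$ [D1].
* **(H3)** $8\kappa-3(1+b^+(Z))+k=2\delta$ and $(\Lambda^2-\operatorname{sign}Z)/4-\kappa=1$.
* **(H4)** For $1\le i\le\delta$ we have a disc bundle $\nu_i$ over a closed connected oriented surface $\Sigma_i$, and a smooth fibre-preserving map $\nu_i\times P\to\mathcal Z$. These maps are embeddings over $B$, and no point lies in three of their images.

**The instanton count.** Let $\mathcal L_i$ be the determinant line of the Dirac operator on $\Sigma_i$ coupled to the complexified $SO(3)$ bundle, dualized so that $c_1(\mathcal L_i)=4\mu(\Sigma_i)$. A *test section* is a smooth gauge-equivariant section of $\mathcal L_i$ depending on an $L^2_3$ connection over $\nu_i$, and possibly on finitely many $L^2_3$ sections of the associated vector bundle. Bump functions in slices give test sections that are nonzero at any prescribed point with trivial stabilizer.

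As in [DK, §9.2], choose a generic fibrewise metric and generic test sections $s_i$ depending only on the connection. Then over $B$, for bundles with $w_2\equiv w$:

* **(G1)** There is no reducible anti-self-dual (ASD) connection.
* **(G2)** For $j\ge1$, no ASD connection of charge $\kappa-j$ satisfies all but at most $2j$ of the equations $s_i=0$.
* **(G3)** The ASD connections of charge $\kappa$ with all $s_i=0$ form a finite, transversely cut out set.

Let $D(B)$ be $4^{-\delta}$ times the signed count in (G3). The usual cobordism makes it independent of these choices. If $B$ is a point, it is $D^w_Z(\Sigma_1\cdots\Sigma_\delta)$.

**The Seiberg–Witten class.** Let $\mathcal R\to P$ be the space of gauge classes of Seiberg–Witten configurations with nonzero spinor on the fibres. We include every spin$^c$ structure whose first Chern class $K$ satisfies $-(K-\Lambda)^2/4\le\kappa$. The parametrized moduli space over $B$ defines a class
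$$SW(B)\in H_*(\mathcal R;\mathbb Q).$$
By (H1), it is independent of the metric and perturbation.

**Theorem 3.1.** If $SW(B)=0$, then $D(B)=0$.

### 3.2 Pairs and perturbations

On a fibre $Z_p$, consider Clifford modules $V=S\otimes E$, where $S$ is a spin$^c$ structure, $E$ is Hermitian of rank two, and $c_1(V^+)=2\Lambda$. Put $\mathfrak g=\mathfrak{su}(E)$, so $w_2(\mathfrak g)\equiv w$.

A *pair* $(A,\psi)$ consists of a unitary Clifford connection on $V$ whose induced curvature on $\det V^+$ is harmonic, and a section $\psi$ of $V^+$. We consider pairs up to isomorphism, and only those for which $\mathfrak g$ has charge at most $\kappa$. Equivalently, we fix the connections on $S$ and $\det E$ and divide by gauge transformations of $E$ with constant determinant. We use Sobolev completions of high order.

Let $F_A$ be the curvature on $\mathfrak g$. Let $q(\psi)\in\wedge^+\otimes\mathfrak g$ correspond under Clifford multiplication to the part of $\psi\psi^*$ that is traceless in both factors. The singular value decomposition of $\psi\in\mathbb C^2\otimes\mathbb C^2$ gives
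$$\langle q(\psi)\cdot\psi,\psi\rangle\ge\tfrac14|\psi|^4.\tag{2}$$

If $\psi\ne0$, let $V_\psi$ be the smallest parallel Clifford submodule containing $\psi$. Call the pair *free* if $V_\psi=V$. Its stabilizer is then trivial.

Otherwise call it *abelian*. In that case $V=W\oplus (W\otimes L)$, where $W=V_\psi$ is a spin$^c$ structure with class $K$ and $c_1(L)=\Lambda-K$. The restriction of $A$ to $W$ determines $A$ up to isomorphism. So the abelian pairs form the space $\mathcal R$. On $\mathcal R$, the equations $F_A^+=q(\psi)$, $D_A\psi=0$ are the Seiberg–Witten equations, perturbed by the harmonic form of $\Lambda$.

Put $\Delta_A=\nabla_A^*\nabla_A$ on $V^+$ and $G=(1+\Delta_A)^{-2}$. A *term* is a finite sum of expressions
$$\sigma(A,\psi)=a_0Ga_1G\cdots Ga_m\psi,\qquad m\ge1,$$
where the $a_i$ are smooth sections over $\mathcal Z$ of $\mathbb C\oplus\wedge^+_{\mathbb C}=\operatorname{End}(S^+)$. The *Gram functions* are the real and imaginary parts of the $L^2$ inner products of terms. They are gauge invariant.

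A *perturbation* $\mathfrak p$ is a finite sum of expressions
$$\beta(\|\psi\|^2)\,\big(f\,q(\sigma),\ \vartheta\cdot\sigma\big).$$
Here $\|\cdot\|$ is the $L^2$ norm, $\beta\in C_c^\infty(\mathbb R)$, $\sigma$ is a term, $f$ is a smooth real function on $\mathcal Z$, and $\vartheta$ is a smooth complex vertical one-form. We study
$$\mathcal F(A,\psi):=\big(F_A^+-q(\psi),\,D_A\psi\big)+\mathfrak p(A,\psi)=0.\tag{3}$$

The same formula makes sense in every charge. Perturbations are smooth and contribute compact operators to the linearization. For $\psi=0$, equation (3) is the ASD equation. At an abelian pair, $\mathcal F$ takes values in the Seiberg–Witten summand $\wedge^+\oplus W^-$.

**Lemma 3.2.**

(a) At a smooth pair with $\psi\ne0$, every vector of $V_\psi^+$, at every point, is the value of a term.

(b) At a smooth free pair, every smooth section of $(\wedge^+\otimes\mathfrak g)\oplus V^-$ is the value of a perturbation. At a smooth abelian pair, the same holds for $\wedge^+\oplus W^-$. Locally in a smooth family of abelian pairs and sections, the coefficients $f,\vartheta$ can be chosen smoothly.

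(c) Gram functions and functions on $P$ separate the smooth points of $\mathcal R$.

*Proof.* First let $\Pi$ be a bounded operator between spaces of $L^2$ spinors that intertwines $G$ and all the coefficients $a$. It preserves $\bigcap_m\operatorname{im}G^m=C^\infty$ and is linear over functions, so it is a smooth bundle map. It intertwines $\Delta_A$, hence also
$$[\Delta_A,f]=\Delta f-2\nabla_{\operatorname{grad}f}.$$
So $\Pi$ is parallel. It extends to a map of Clifford modules because it commutes with $\operatorname{End}(S^+)$.

(a) Let $H$ be the $L^2$ closure of the space of values of terms. It is invariant under $G$, the coefficients, and their adjoints. The observation therefore applies to the orthogonal projection onto $H$. Since $G\psi\in H$ and $G$ is injective, $\psi\in H$. Hence $H=L^2(V^+_\psi)$. Applying $G$ shows that the values of terms are dense in $L^2_4(V_\psi^+)\subset C^0$. Evaluation at each point is therefore onto.

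(b) The vectors $q(s\otimes e)$ span $\wedge^+\otimes\mathfrak g$. If $e$ stays in one line, they span the corresponding copy of $\wedge^+$. By (a) and compactness of $Z$, there are finitely many terms $\sigma_l$ for which the bundle map
$$(f_l,\vartheta_l)_l\longmapsto\sum_l\big(f_l\,q(\sigma_l),\vartheta_l\cdot\sigma_l\big)$$
surjects onto the required bundle. Use its least-norm right inverse, which varies smoothly.

(c) If two abelian pairs on one fibre have the same Gram functions, then $\sigma(A,\psi)\mapsto\sigma(A',\psi')$ extends to a unitary operator $H\to H'$. By the observation, it gives a parallel isomorphism $W\to W'$. It sends $G\psi$ to $G\psi'$, hence $\psi$ to $\psi'$. ∎

### 3.3 Compactness

**Lemma 3.3.** Let $\mathfrak p$ range over a bounded set in a finite-dimensional space of perturbations.

The charges of solutions of (3) are bounded below. Every sequence of solutions has a subsequence converging smoothly, up to isomorphism, away from a finite set $\mathbf x$. The limit extends to a smooth solution of (3) whose charge is smaller by at least $|\mathbf x|$. The Gram functions and $\|\psi\|$ converge to their values on this limit.

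For abelian solutions one can take $\mathbf x=\emptyset$. The limit is then abelian, or is a reducible ASD connection with $\psi=0$.

*Proof.* Kato's inequality gives $|(1+\Delta_A)^{-1}\eta|\le(1+\Delta)^{-1}|\eta|$ pointwise. The scalar operator $(1+\Delta)^{-2}$ maps $L^2$ to $L^\infty$. So each term satisfies $|\sigma|\le C\|\psi\|$ independently of $A$. The cutoffs $\beta$ then give $|\mathfrak p|\le C$ on all pairs.

Pair the Weitzenböck formula with $|\psi|^{2m}\psi$, and use (2) and (3). This gives
$$\int|\psi|^{2m}|\nabla_A\psi|^2+\tfrac14\int|\psi|^{2m+4}\le C_m\int\big(|\psi|^{2m+2}+|\psi|^{2m}|\nabla_A\psi|\big).$$
By Young's inequality, $\nabla_A\psi$ is bounded in $L^2$ and $\psi$ is bounded in every $L^\ell$, $\ell<\infty$. Hence $F_A^+$ is bounded in every such $L^\ell$. The Chern–Weil formula now bounds the charge below and $\|F_A\|$ above.

Introduce an auxiliary spinor $\eta$ for each of the finitely many applications of $(1+\Delta_A)^{-1}$ in $\mathfrak p$. Each satisfies
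$$(1+\Delta_A)\eta=a\eta',\tag{4}$$
where $\eta'$ is $\psi$ or an earlier auxiliary spinor. Thus $\eta$ is bounded in every $L^\ell$ and $\nabla_A\eta$ is bounded in $L^2$. Pass to a subsequence along which the base point, the perturbation and $\|\psi\|$ converge. Equations (3) and (4) are now a *local* system with convergent coefficients, and it is elliptic in Coulomb gauge.

After passing to a subsequence, the curvature concentrates only at a finite set $\mathbf x$. Elsewhere use Uhlenbeck's Coulomb gauges on balls of small energy [U1]. The bounds on $F_A^+$ give interior $L^\ell_1$ bounds on the connection. Bootstrapping (3) and (4) then bounds all derivatives of all the fields. This gives smooth convergence away from $\mathbf x$.

The limit has finite energy, so its connection extends over $\mathbf x$ in an $L^2_1$ Coulomb gauge [U2]. Since $F^+\in L^\ell$, it lies in $L^\ell_1$; compare [Kr, §3]. The spinors lie in $L^2_1$. Points have zero capacity in dimension four, so (3) and (4) hold weakly across $\mathbf x$. The same bootstrap makes all the fields smooth.

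Solutions of (4) on a closed manifold are unique. The limiting auxiliary spinors are therefore exactly those of the limiting pair. The $L^\ell$ bounds rule out concentration of spinors, so $\|\psi\|$ converges to the norm of the limit, and the limit solves (3). The same reasoning applies to any Gram function.

Since $F^+$ does not concentrate, each point of $\mathbf x$ lowers the charge by a positive integer. Finally, an abelian curvature is a closed form. Bounds on its $L^2$ norm and on its self-dual part in $L^\ell$ bound it in $L^\ell$, so it cannot concentrate. ∎

Note that the limiting equation does not depend on the positions of the bubbles.

### 3.4 Removing the abelian solutions

Assume $SW(B)=0$. We will enlarge $P$ by multiplying it with discs and adding components to $R$. All other data are pulled back.

**Proposition 3.4.** After such an enlargement, which replaces $B$ by $m\ge1$ equally oriented copies of itself, there are a perturbation $\mathfrak p$ and a map $\tilde R(p,A,\psi)\in\mathbb R^r$ with these properties.

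1. $\tilde R$ is a smooth function of $p$, $\|\psi\|^2$ and finitely many Gram functions.
2. $\tilde R=R(p)$ when $\|\psi\|$ is small or $p$ is near $\partial P$.
3. The equations $\mathcal F=0$, $\tilde R=0$ have no abelian solution.

*Proof.* By (G1) and Lemma 3.3, the abelian solutions over $B$ form a compact set. By Lemma 3.2(b) and Sard's theorem, a small perturbation makes this set a regular solution set $M$ of the abelian equations. Write $\mathcal F_0$ for the resulting map. The closed oriented manifold $M$, whose components may have different dimensions, represents $SW(B)=0$.

*Step 1: realize a null-homology by solutions.* A null-homology is carried by a finite complex, which we can push over the interior of $P$. Thickening and smoothing it gives:

* an open set $\Omega\subset\mathbb R^e$ containing $M$;
* a compact set $C$ with $M\subset C\subset\Omega$, in which $M$ is rationally null-homologous;
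* a smooth family $\iota:\Omega\to\mathcal R$ of smooth pairs extending the inclusion of $M$.

By Lemma 3.2(b) and a partition of unity, there are perturbations $\mathfrak q_y$, with coefficients smooth in $y\in\mathbb R^e$, such that
$$\mathcal F_0(\iota(y))+\mathfrak q_y(\iota(y))=0\qquad(y\in C).$$
For $y\in M$, both summands vanish.

Add parameters $(y,s)$ in a large disc, use the equation $\mathcal F_0+s\mathfrak q_y=0$, and append $(y,s)$ to $R$. This changes neither $B$ nor $M$. Let $T$ be the space of all abelian solutions of this equation, with no condition on $R$.

In $T$, move each point $(\iota(y);0,0)$ of $M$ linearly to $(\iota(y);y,0)$, and then to $(\iota(y);y,1)$. The final map extends over $C$. Hence $M$ is rationally null-homologous in a compact subset of $T$.

Add finitely many further parameters $v_l$, add $\sum v_l\mathfrak p_l$ to the equation, and append the $v_l$ to $R$. By Lemma 3.2(b) we can make the abelian equations regular along that compact subset. Near it, the enlarged $T$ is a manifold, oriented by (H2). Choose a compact codimension-zero submanifold $T_0$ of this manifold, containing $M$ in its interior, with $[M]=0$ in $H_*(T_0;\mathbb Q)$. The zero set of $R$ on $T$ is $M$, and it is transverse.

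*Step 2: kill the remaining torsion.* The map $R$ defines a stable cohomotopy class $\theta\in\pi_s^r(T_0,\partial T_0)$. Its image in $H^r(T_0,\partial T_0;\mathbb Q)$ is Poincaré dual to $[M]$, so it vanishes. By Serre's finiteness theorem, $m\theta=0$ for some $m\ge1$.

Add a complex parameter $\zeta$ with $|\zeta|\le2$, and append $\zeta^m-1$ to $R$. This replaces $B$ by $m$ copies, $T_0$ by its product with a disc, and $\theta$ by a suspension of $m\theta=0$. Add further real parameters, appended unchanged to $R$, until $\dim T_0\le2r-4$.

We are now in the stable range. The exact sequence of $(T_0,\partial T_0)$ shows that $R|_{\partial T_0}$ extends to a nowhere zero map on $T_0$. We obtain a continuous nowhere zero map $R':T\to\mathbb R^r$ equal to $R$ outside $T_0$.

*Step 3: approximate.* Choose $\epsilon>0$ and a cutoff $\gamma(p,\|\psi\|^2)\in[0,1]$ that equals 1 on $T_0$ and vanishes near $\partial P$ and for $\|\psi\|\le\epsilon$. The set $T_\epsilon=T\cap\{\|\psi\|\ge\epsilon\}$ is compact by Lemma 3.3.

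By Lemma 3.2(c) and the Stone–Weierstrass theorem, there is a polynomial $\varrho$ in Gram functions, with coefficients smooth on $P$, such that
$$|\varrho-(R'-R)|<\min_{T_\epsilon}|R'|\quad\text{on }T_\epsilon .$$
Put $\tilde R=R+\gamma\varrho$. On $T$ we have $\tilde R-R'=\gamma\,(\varrho-(R'-R))$. So $\tilde R$ has no zero on $T$. ∎

### 3.5 Proof of Theorem 3.1

Use the equations of Proposition 3.4. Let $\mathcal M_j$ be the set of pairs of charge $\kappa-j$ satisfying $\mathcal F=0$, $\tilde R=0$, and all but at most $2j$ of the equations $s_i=0$. These sets stay away from $\partial P$.

By (H4), each bubble point destroys at most two of the equations $s_i=0$. Lemma 3.3 therefore shows that a sequence in $\mathcal M_j$ has a subsequence that either converges in $\mathcal M_j$ or has its limit in some $\mathcal M_{j'}$ with $j'>j$.

We now make finitely many small changes to the equations, none of which affects pairs with $\psi=0$. By Lemma 3.3 and (G1), the absence of abelian solutions persists under small changes. So does any statement of the form "$\mathcal M_{j'}=\emptyset$ for all $j'>j$".

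*The instantons.* The points of $\mathcal M_0$ with $\psi=0$ are $m$ copies of the set in (G3). At each of them the linearized spinor equation is complex linear, of index 1 by (H3).

Suppose it is not onto. Choose $\psi\neq0$ in its kernel. Since $A$ is irreducible, $(A,\psi)$ is free. By Lemma 3.2, some operator $\sum\vartheta_l\cdot\sigma_l$ takes $\psi$ outside the image. Adding a small multiple of it, with $\beta=1$ near zero, reduces the cokernel. After finitely many steps the linearized spinor equation is onto, with kernel $\mathbb C$, at all these points.

In a gauge slice at such a point, the solutions then form a smooth surface. The stabilizer $U(1)$ acts on its tangent plane $\mathbb C$ by rotation. So $\mathcal M_0$ is locally a half-open interval ending at the instanton.

*Lower charges.* For large $j$ the set $\mathcal M_j$ is empty. Suppose $j\ge1$ and $\mathcal M_{j'}=\emptyset$ for all $j'>j$. Then $\mathcal M_j$ is compact. By (G2) and Proposition 3.4, it consists of free pairs.

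At a free pair we can vary each equation independently:

* $\mathcal F$, by Lemma 3.2(b);
* $\tilde R$, by adding a constant vector times a cutoff;
* $s_i$, by adding a test section times a cutoff. As extra arguments of the test section, use contractions of finitely many $q(\sigma)$ with self-dual forms. By Lemma 3.2(a) these can be chosen to span $\mathfrak g$, so the stabilizer over $\nu_i$ is trivial.

Here the cutoffs are functions of $(p,\|\psi\|^2)$ vanishing near $\psi=0$ and near $\partial P$. The modified $s_i$ still passes to limits that have no bubble in the image of $\nu_i$.

By compactness, finitely many such variations give transversality along $\mathcal M_j$, for every choice of omitted equations. Lowering the charge by one lowers the ASD index by 8 and raises the real Dirac index by 2. Each zero set in question thus has expected dimension at most
$$1-6j+4j<0.$$
By Sard's theorem, a small variation makes $\mathcal M_j$ empty. By downward induction, $\mathcal M_j=\emptyset$ for all $j\ge1$.

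*The cobordism.* Now $\mathcal M_0$ is compact. One more small variation, supported away from the instantons, makes it a one-manifold whose boundary is the set of instantons. It is oriented by (H2) and the complex orientation of the Dirac index. The linearization at a boundary point splits into its ASD and Dirac parts, so the boundary orientation is the instanton sign, up to one overall sign. Hence $m\,4^\delta D(B)=0$. ∎

## 4. Proof of Theorem C

### 4.1 A family over the circle

Let $N=(S^2\times S^2)\#\overline{\mathbb{CP}}{}^2$. Its homology has a basis $F,F',E$, whose only nonzero products are $F\cdot F'=1$ and $E^2=-1$.

We obtain $N$ by surgery on a framed circle in $\overline{\mathbb{CP}}{}^2$. Following Wall [W2], move this circle around a loop of embeddings that sweeps out $2E$ and misses a fixed ball. The framing closes up because $w_2(2E)=0$. Fibrewise surgery gives a bundle $\mathcal N\to S^1$, trivial on the ball, with monodromy
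$$f(F)=F,\qquad f(E)=E+2F,\qquad f(F')=F'+2E+2F.$$

The surgery has codimension three. By the parametrized Gromov–Lawson theorem [EF], $\mathcal N$ has a fibrewise metric of positive scalar curvature that is standard on a smaller ball.

The map $f$ preserves the homology orientation, and $((fE-E)/2)^2=0$. A nontrivial power of $f$ fixes only multiples of $F$, so $\langle f\rangle$ acts freely on characteristic vectors.

In the hyperbolic plane of period points of $N$, let $\mathcal W$ be the union of the walls $\xi^\perp$ with $\xi$ characteristic and $\xi^2=-1$. Exactly one of $\pm\xi$ has $((\xi-E)/2)^2$ even. Use it to coorient the wall. This coorientation is $f$-invariant.

**Lemma 4.1.** A path from a generic period point $\omega$ to $f\omega$ has intersection number $\pm1$ with $\mathcal W$.

*Proof.* By $f$-invariance the number is independent of $\omega$. Put $\omega(s)=\frac{1+s^2}2F+F'-sE$. Then $\omega(s)^2=1$ and $f\omega(s)=\omega(s-2)$.

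Write $\xi=aF+bF'+cE$ with $a,b$ even and $2ab-c^2=-1$. Then
$$2b\,\xi\cdot\omega(s)=(c+bs)^2+b^2-1,$$
which is positive if $b\ne0$. If $b=0$, then $c=\pm1$ and the wall is met at $s=\mp a$. So the segment $-1\le s\le1$ crosses exactly one wall, once and transversely. ∎

### 4.2 Stabilization

Let $X$ be marked and $w\not\equiv0 \pmod 2$. Let $z=h_1\cdots h_\delta$ with $h_i\in\mathbb L$ and $\delta\equiv\delta_0\pmod 4$. Define $\kappa_X$ by $8\kappa_X-3(1+b^+(X))=2\delta$. Suppose $\Lambda\in\mathbb L$ satisfies
$$\Lambda\equiv w+w_2(X)\pmod 2,\qquad(\Lambda^2-\operatorname{sign}X)/4-\kappa_X=1.\tag{5}$$

Form the fibrewise connected sum of $X$ with $k$ independent copies of $\mathcal N$. This is a bundle over the torus $T^k$ with fibre $X\#kN$. Give it the classes $w+E_1+\dots+E_k$ and $\Lambda$, the charge $\kappa_X+k/4$, and fixed surfaces in $X$ representing the $h_i$. Then (H1)–(H4) hold with $P=B=T^k$.

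The monodromy group $\mathbb Z^k$ acts freely on spin$^c$ structures. So each component of $\mathcal R$ lies over the universal cover $\mathbb R^k$. It is homotopy equivalent to the configuration space of one spin$^c$ structure on one fibre, hence to $\mathbb{CP}^\infty$.

Index these components by $K+\xi$, where $K\in\mathbb L$ and $\xi=(\xi_1,\dots,\xi_k)$ runs over fixed orbit representatives. Let $\theta_{K,\xi}$ be the standard homology generator, in the fibre over the base point, in the dimension of the parametrized moduli space. Set it equal to zero if that dimension is negative.

**Lemma 4.2.** For this family,
$$D(T^k)=\pm2^kD^w_X(z),\qquad SW(T^k)=\sum_{K,\xi}c(K,\xi)\,SW_X(K)\,\theta_{K,\xi}.$$
The sign and the integers $c(K,\xi)$ are the same for all manifolds marked by $\mathbb L$.

*Proof.* We apply connected-sum gluing at all $k$ necks. The two invariants are independent of the metric, so we may use different metrics for them. Write $\omega_t$ for the period point of $N$ at time $t$.

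*Instantons.* Shrink the necks. A sequence of the counted instantons converges to ASD connections on the summands, possibly with bubbles. On each copy of $N$ the charge is congruent to $1/4$ modulo 1, so it is at least $1/4$. The charge on $X$ is therefore $\kappa_X-j$ with $j\ge0$, and there are at most $j$ bubbles. By (G2) for $X$, we have $j=0$.

Thus the limit on $X$ is one of the points counted by $D^w_X(z)$, and each limit on $N$ has charge $1/4$. Irreducible connections of that charge have index $-4$, so they do not occur in a generic loop of metrics. Each limit on $N$ is therefore reducible, and $\omega_{t_i}$ lies on a wall $\xi_i^\perp\subset\mathcal W$. For a generic loop this reducible has $H^1=0$ and $H^2=\mathbb R\oplus\mathbb C$.

The gluing theorem [DK, §7.2] describes the nearby solutions as the zeros of a section of
$$\bigoplus_{i=1}^k(\mathbb R\oplus TS^2)\longrightarrow\prod_{i=1}^k(I_i\times S^2).$$
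Here $I_i$ is a short interval around $t_i$, and $S^2=SO(3)/SO(2)$ is the gluing parameter. The $i$th real component approximates a fixed nonzero multiple of $\xi_i\cdot\omega_t$.

The count is a relative Euler number, and so is the product of the counts for one neck. By [Ru, §3.1], each factor is twice the local intersection number with $\mathcal W$. Summing over crossings and applying Lemma 4.1 gives the first formula.

*Monopoles.* Use a generic positive scalar curvature metric on $\mathcal N$, a generic perturbation supported in $X$, and long necks. Solutions for $K+\xi$ converge to a point of the regular moduli space $M_X(K)$ and a reducible on each copy of $N$. Hence $\xi_i\cdot\omega_{t_i}=0$ for every $i$. There are finitely many such $t\in\mathbb R^k$, because walls of a given square are locally finite and $\langle f\rangle$ acts freely.

At such a crossing, the Dirac operator on $N$ is injective, with cokernel of dimension $n_i=-(\xi_i^2+1)/8$. As in the blow-up formula ([Ni, Chapter 4]; see [BK] for the version with parameters), the nearby moduli space is the zero set of a section of
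$$\bigoplus_{i=1}^k\big(\mathbb R\oplus\mathcal U^{\oplus n_i}\big)\longrightarrow M_X(K)\times\prod_i I_i,$$
where $\mathcal U$ is the base-point line bundle. The real components again change sign across the intervals.

If $d(K)\ge2\sum n_i$, the top power of $c_1(\mathcal U)$ therefore evaluates on this zero set to $\pm SW_X(K)$, with sign given by the crossing directions. Otherwise the contribution is zero. Summing over crossings gives the second formula.

In both calculations the determinant lines are identified by excision. The signs depend only on the homology orientations, the lattice data and the crossings, and so not on $X$. ∎

### 4.3 Conclusion of the proof

Clear denominators and repeat manifolds, so that each $a_i=\pm1$. By (Q1), the hypothesis is preserved when we blow up all the $X_i$. Again by (Q1), it suffices to treat monomials $z=h_1\cdots h_\delta$ with no point class, assuming that $b^-\ge3$ and that $w\cdot E$ is odd for some $E$ with $E^2=-1$. We may also assume $\delta\equiv\delta_0 \pmod 4$.

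We first solve (5). For $\Lambda\equiv w+w_2$, the Dirac index $n(\Lambda)=(\Lambda^2-\operatorname{sign})/4-\kappa_X$ is an integer. Adding $2E$ to $\Lambda$ changes it by the odd number $\Lambda\cdot E-1$, so we can make it odd.

The lattice contains the sum of two hyperbolic planes, and any vector of that sum can be moved into one plane by an isometry. So there is a hyperbolic pair $u,v$ orthogonal to $\Lambda$. Since $n(\Lambda+2u+2jv)=n(\Lambda)+2j$, we can achieve $n=1$.

By (Q4), for large $k$ all the $X_i\#kN$ are diffeomorphic, compatibly with their markings by $\mathbb L\oplus H^2(N)^k$. Take the family of §4.2 for each $X_i$, pulled back to its own copy of $T^k\times[-1,1]$. Join these bases in a tree by one-handles attached to the faces $T^k\times\{1\}$. Extend the bundle over the handles using the diffeomorphisms.

Call the resulting base $P$. Let $R$ be the interval coordinate, extended positively over the handles. Orient $P$ so that the $i$th component of $B=R^{-1}(0)$ is $T^k$ with sign $a_i$.

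Represent each $h_j$ by surfaces of the same genus in all the $X_i$. Homologous maps from a surface to a simply connected manifold are homotopic. Generic one-parameter homotopies of three surfaces in a four-manifold have no common point. After thickening, such homotopies extend the maps of (H4) over the handles. So (H1)–(H4) hold.

Transport along the handles identifies the classes $\theta_{K,\xi}$ of the different tori. By Lemma 4.2,
$$SW(B)=\sum_{K,\xi}c(K,\xi)\Big(\sum_ia_iSW_{X_i}(K)\Big)\theta_{K,\xi}=0.$$
Theorem 3.1 gives $0=D(B)=\pm2^k\sum_i a_iD^w_{X_i}(z)$. ∎

## 5. Proof of Theorem B

Let $\mathbf W_X^w(h)$ be the right side of (1), and put
$$\mathcal E_X(h,\lambda)=D^w_X(e^{h+\lambda x})-\tfrac12\Big(e^{2\lambda}\,\mathbf W^w_X(h)+i^{-\delta_0}e^{-2\lambda}\,\mathbf W^w_X(ih)\Big).$$
Theorem B is equivalent to $\mathcal E_X=0$. The subtracted expression is linear in $SW_X$. By Theorem C, every linear relation among Seiberg–Witten invariants of marked manifolds also holds among their series $\mathcal E$.

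By (Q1), blowing up preserves simple type, and Theorem B for a blow-up implies it for $X$. So we may assume that $c_1^2(X)=-s<0$ and $X=X'\#\overline{\mathbb{CP}}{}^2$, where $\mathbb L'=H^2(X')$ is odd and has $b^-\ge3$. Write $\mathbb L=H^2(X)=\mathbb L'\oplus\mathbb ZE$ and $n=\chi_h$.

By the classification of indefinite forms, $\mathbb L$ is the lattice of $E(n)\#s\overline{\mathbb{CP}}{}^2$. Let $\mathcal V\subset\mathbb Q[\mathbb L]$ be the span of the Seiberg–Witten invariants of that manifold under all markings. Let a bar denote the involution $[K]\mapsto[-K]$.

**Lemma 5.1.** Suppose $K$ is characteristic, $K^2=-s$, $K\cdot F=F^2=0$, and $K,F$ form a basis of a primitive sublattice. For $j\in\mathbb Z$, put $g=([4jF]-1)^{n+s}[K]$. Then $g+(-1)^n\bar g\in\mathcal V$.

*Proof.* By primitivity there is $F'$ with $F'\cdot F=1$ and $F'\cdot K=0$. Its square is even, so adding a multiple of $F$ makes it zero. Then $K$ is primitive and characteristic in the odd unimodular lattice $\langle F,F'\rangle^\perp$. By (Q4), all pairs $(K,F)$ as in the statement are related by isometries. We may therefore take $F$ to be the elliptic fibre and $K=nF+\sum E_i$.

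For integers $a_i$, put $v=2\sum a_iE_i$. The isometry
$$y\mapsto y+(y\cdot F)v-(y\cdot v)F-\tfrac12v^2(y\cdot F)F$$
fixes $F$ and sends $E_i$ to $E_i+2a_iF$. Apply these isometries to (Q2) and take linear combinations. With $t=[F]$, we find that
$$(t-t^{-1})^{n-2}\sum_{\epsilon\in\{\pm1\}^s}\Psi(t^{2\epsilon_1},\dots,t^{2\epsilon_s})\Big[\sum_i\epsilon_iE_i\Big]\in\mathcal V$$
for every Laurent polynomial $\Psi$.

Take $\Psi=\varphi(y_1)\prod_{i\ge2}(y_1y_i-1)$. Only the two constant sign vectors $\epsilon$ survive. The element becomes $g'+(-1)^n\bar g'$, where
$$g'=\varphi(t^2)\,t^{2-2n}(t^2-1)^{n-2}(t^4-1)^{s-1}[K].$$
A suitable Laurent polynomial $\varphi$ gives $g'=g$. ∎

For $u,v\in\mathbb L'$ with $u^2=v^2=u\cdot v=0$, define an isometry of $\mathbb L$ by
$$\tau(y)=y+4F_y,\qquad F_y=(y\cdot u)v-(y\cdot v)u.$$
Then $F_y^2=y\cdot F_y=0$ and $\tau^m(y)=y+4mF_y$.

Let $K$ be a basic class of $X$. By simple type and (Q1), $K^2=-s$ and $K\cdot E=\pm1$. If $F_K=0$, then $(\tau-1)[K]=0$. Otherwise write $F_K=jF$ with $F\in\mathbb L'$ primitive. Because $K\cdot E=\pm1$ and $F\cdot E=0$, the pair $(K,F)$ spans a primitive sublattice. Moreover
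$$(\tau-1)^{n+s}[K]=([4jF]-1)^{n+s}[K].$$
Grouping $K$ with $-K$ and using Lemma 5.1, we get $(\tau-1)^{n+s}SW_X\in\mathcal V$.

The isometry $\tau$ is unipotent, so it preserves the homology orientation. It is the identity modulo 4, so replacing $w$ by $\tau^{\pm1}w$ changes neither $D^w_X$ nor $\mathbf W^w_X$. Apply Theorem C to the elliptic models and to $X$ with its marking changed by powers of $\tau$. Since $\mathcal E=0$ for the models,
$$\sum_{m=0}^{n+s}(-1)^m\binom{n+s}m\,\mathcal E_X(\tau^{-m}h,\lambda)=0.\tag{6}$$

The series $\mathcal E_X$ has the form in (Q3), and the exponentials there are linearly independent over polynomials. Let $\mathcal K$ be the finite set of characteristic vectors that occur in $\mathcal E_X$.

Suppose $K\in\mathcal K$. Since $\mathbb L'$ is odd, $K$ has a nonzero component in $\mathbb L'$. Isotropic vectors span $\mathbb L'\otimes\mathbb Q$, so we can choose $u$ with $K\cdot u\ne0$. Since $b^\pm(\mathbb L')\ge3$, we can then choose $v$ independent of $u$. For this $\tau$ we have $F_K\neq0$, so the orbit of $K$ is infinite.

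Replace $K$ by the last element of its orbit that lies in $\mathcal K$. Then $\tau^{n+s}K$ occurs in exactly one summand of (6), which is impossible. Hence $\mathcal K=\emptyset$ and $\mathcal E_X=0$. ∎

**Corollary 5.2.** If $X$ is standard and of Seiberg–Witten simple type, and $z$ is a monomial in $x$ and integral homology classes, then
$$D^w_X(z)\in2^{\,2+c_1^2-\chi_h}\,\mathbb Z.$$

*Proof.* The number $D^w_X(h_1\cdots h_dx^m)$ is either zero or $2^m\partial_{h_1}\cdots\partial_{h_d}\mathbf W^w_X(0)$. The derivatives of $e^{h\cdot h/2+K\cdot h}$ at zero in integral directions are integers. ∎

## 6. Proof of Theorem A

Write $Y_n=S^3_n(J)$. By Theorem 1.1, we may suppose that $J$ has genus two and that there is an orientation-preserving diffeomorphism $\phi:Y_2\to Y_{-2}$.

### 6.1 A cobordism that is invertible modulo two

Let $W_n:Y_n\to Y_{n+1}$ be the cobordism given by a $(-1)$-framed two-handle on a meridian of $J$. Blowing down shows that its signature is $\operatorname{sgn}(n+1)-\operatorname{sgn}(n)-1$. So $W_{-1}$ and $W_0$ have signature $0$, while $W_{-2}$ and $W_1$ have signature $-1$.

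Let $I(Y_n)$ be Floer's instanton homology, generated by irreducible connections modulo determinant-one gauge transformations. We use the bundle with $w_2\ne0$ on $Y_0$ and the trivial bundle on $Y_{\pm1}$ and $Y_{\pm2}$. Since $H_1(Y_{\pm2})=\mathbb Z/2$, their reducible flat connections are central and nondegenerate. So Floer's definition for homology spheres applies to them.

**Lemma 6.1.** For $n=-2,-1,0,1$, the cobordism $W_n$, with a suitable bundle, induces an isomorphism $I(Y_n;\mathbb F_2)\to I(Y_{n+1};\mathbb F_2)$.

*Proof.* Since $I(S^3)=0$, it suffices to have the exact triangle
$$\cdots\to I(S^3)\to I(Y_n)\to I(Y_{n+1})\to I(S^3)\to\cdots .$$
For $n=-1,0$ this is Floer's theorem [BD, Sc].

For $n=-2,1$, use the proof in [Sc, §5]. In Floer's construction the bundle is twisted along the surgery core in one of the three manifolds. Choose that manifold to be $S^3$, so that all three bundles are trivial.

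That proof considers composites of $\ell\le3$ consecutive cobordisms of the triangle, with $(\ell-1)$-parameter families of metrics. For $\ell=0$ one divides by translation instead. It counts points and ends of moduli spaces of dimension at most one, with irreducible limits. Its calculations on the pieces cut off along $S^3$ and $S^1\times S^2$ are independent of the knot exterior. The hypothesis on the three-manifolds serves only to exclude broken solutions with a reducible intermediate limit or a reducible main component. We check that these are still excluded.

Divide such a broken solution into irreducible components and maximal reducible stretches. Count each cut-off piece with the main component to which it is attached. An irreducible component over $\ell'$ cobordisms has index at least $1-\ell'$, by the same transversality as in [Sc].

A reducible stretch has central limits at both ends. It lies over a composite $C$ of $\ell'\ge0$ cobordisms, with $b_1(C)=0$. Each triangle has two negative definite cobordisms and one positive definite cobordism, so $b^+(C)\le\min(\ell',1)$. For small perturbations its charge $\kappa$ is nonnegative. Including the two stabilizers at its ends, its contribution to the index is
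$$8\kappa-3(1+b^+(C))+6\ \ge\ 3-3b^+(C)\ \ge\ 1-\ell'.$$

The outer limits are irreducible, so there are at least two irreducible components as well as a reducible stretch. The total index is at least $3-\ell$. The parametrized moduli space then has dimension at least two. So these broken solutions do not occur, and the proof applies. ∎

Define
$$U=W_0\cup W_1\cup_\phi W_{-2}\cup W_{-1}:\ Y_0\longrightarrow Y_0 .$$
It consists of four two-handles, so
$$\chi(U)=4,\qquad\operatorname{sign}U=-2.\tag{7}$$

The bundles on its ends admit no reducible flat connections, so $U$ induces a chain map over $\mathbb Z$. Modulo 2, the induced map is the composite of the maps in Lemma 6.1 and $\phi_*$. Indeed, a reducible stretch can lie only over the negative definite part $W_1\cup_\phi W_{-2}$. It contributes at least 3 to the index, so it does not affect the composition law.

The mapping cone of this chain map is finitely generated and acyclic modulo 2. Its homology is therefore finite of odd order. Consequently the induced endomorphism $\Phi$ of $I(Y_0;\mathbb Z)/\text{torsion}$ satisfies
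$$\det\Phi\ \text{ is odd}.\tag{8}$$

### 6.2 Closing up

Let $\Sigma\subset Y_0$ be a capped-off genus-two Seifert surface. By Gabai [Ga], it is a leaf of a smooth taut foliation. By Eliashberg and Thurston [ET], $Y_0\times[-1,1]$ has a symplectic form that is positive on $\Sigma\times\{0\}$ and weakly fills contact structures on both boundary components.

At each end, attach Weinstein handles along curves generating the fundamental group, with framings chosen so that the new boundary is a rational homology sphere. The filling can then be deformed near its boundary to a strong filling [Et]. Every closed contact three-manifold has a simply connected symplectic cap with $b^+>0$ [EMM, Theorem 1.13]. Attaching two such caps gives a standard symplectic manifold
$$X_0=X_L\cup_{Y_0}X_R$$
in which both halves are simply connected and $\Sigma$ is symplectic.

A generator of $H_1(Y_0)$ bounds in both halves. So there is a class $w_0$ with $w_0\cdot\Sigma=1$. For even $m\ge0$, set
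$$X_m=X_L\cup\underbrace{U\cup\dots\cup U}_{m}\cup X_R .$$
Glue the bundles, and let $w_m$ be an integral lift of the resulting class $w_2$.

The manifold $X_m$ is simply connected because $U$ consists of two-handles. By (7), $b^+(X_m)=b^+(X_0)+m$, so $X_m$ is standard. Also by (7),
$$(c_1^2-\chi_h)(X_m)=(c_1^2-\chi_h)(X_0)+\tfrac32m.\tag{9}$$

Each $X_m$ has Seiberg–Witten simple type. To see this, use the following inequality of Ozsváth and Szabó [OS]. If $b_1=0$ and $b^+>1$, a basic class $K$ and a non-torsion surface $\Sigma$ of genus $g>0$ and nonnegative square satisfy
$$|K\cdot\Sigma|+\Sigma^2+2d(K)\le2g-2.$$
Our $\Sigma$ is non-torsion because $w_m\cdot\Sigma$ is odd. Hence $d(K)\le1$. Since $d(K)$ is even, it is zero.

**Lemma 6.2.** There are monomials $z_L,z_R$ in the point class and integral classes of $X_L,X_R$ such that $D^{w_0}_{X_0}(z_Lz_R)\ne0$.

*Proof.* By Mayer–Vietoris, the classes coming from the two halves generate $\Sigma^\perp$. So it suffices to show that (1) is not identically zero on $\Sigma^\perp$.

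The canonical class $K$ has $SW(K)=\pm1$ by Taubes [Ta], and $K\cdot\Sigma=2$ by adjunction. Any class with the same restriction to $\Sigma^\perp$ is $K+a\Sigma$, with square $K^2+4a$. By simple type it is not basic unless $a=0$. So the exponential $e^{K\cdot h}$ is not cancelled on $\Sigma^\perp$. ∎

### 6.3 The contradiction

Let $\alpha\in I(Y_0;\mathbb Q)$ and $\beta\in I(Y_0;\mathbb Q)^*$ be the relative invariants of $(X_L,z_L)$ and $(X_R,z_R)$. The gluing theorem for admissible bundles [D2] gives
$$D^{w_m}_{X_m}(z_Lz_R)=\pm\beta(\Phi^m\alpha),$$
after absorbing a fixed normalization constant into $\beta$. By Lemma 6.2, $\beta(\alpha)\ne0$.

By (8), $\Phi$ has finite order modulo every power of 2. Choose even integers $m_j\to\infty$ with $\Phi^{m_j}\equiv1\pmod{2^j}$. Then, in the 2-adic topology,
$$\beta(\Phi^{m_j}\alpha)\longrightarrow\beta(\alpha)\neq0 .$$

On the other hand, Corollary 5.2 and (9) give
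$$\beta(\Phi^{m_j}\alpha)\in2^{\,c+3m_j/2}\,\mathbb Z$$
for a constant $c$. So the same sequence tends 2-adically to zero. This contradiction shows that $\phi$ does not exist, and proves Theorem A. ∎
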